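# Weak approximation on a K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K3 surface z² = (x₁³ − x₁)(x₂³ − x₂) satisfies weak approximation over ℚ(i). To our knowledge this is the first K3 surface with a rational point for which Skorobogatov's conjecture is proved. We also prove weak weak approximation for infinitely many geometrically distinct K3 surfaces. As an application, we obtain non-thin sets of rank jumps in quadratic twist families with prescribed local behaviour of the new points. All results are unconditional.

## 1. Introduction

Let X be a smooth projective variety over a number field k. It satisfies *weak approximation* if X(k) is dense in ∏_v X(k_v). It satisfies *weak weak approximation* if this holds after omitting finitely many places.

Weak weak approximation implies that X(k) is not thin [Se, Thm. 3.5.7]. For an elliptic surface it also implies that the Mordell–Weil rank jumps on a non-thin set of fibres [CT]. Loughran and Salgado [LS] use it, for Châtelet surfaces, in their study of rank jumps on geometrically rational elliptic surfaces.

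The next class of surfaces is that of K3 surfaces. Skorobogatov [Sk] conjectured that their rational points are dense in the Brauer–Manin set. This would imply weak weak approximation whenever there is a rational point.

### Previous results

- Rational points are known to be non-thin on some K3 surfaces, by Corvaja–Zannier [CZ] and Demeio [D]. Gvirtz-Chen and Mezzedimi [GM] proved this, after a finite extension, for every K3 surface with two elliptic fibrations.
- Swinnerton-Dyer [SD] proved 2-adic density of rational points on certain diagonal quartics. Pannekoek [P] found a Kummer surface whose rational points are dense in X(ℚ_p) for each prime p ≡ 3 mod 4 with p > 7.
- Very recently, Konstantinou, Navone and Spencer [KNS] found a Kummer surface with p-adic density at each prime p.

Density at each place separately is much weaker than density in the product. Wittenberg's survey [W] records that Skorobogatov's conjecture is not known for a single K3 surface with a rational point; see also [EJ]. We know of no earlier K3 surface proved to satisfy even weak weak approximation. Over global fields of characteristic 2 the analogous conjecture is false [V].

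### New results

For an elliptic curve E: y² = f(x), the Kummer surface Km(E×E) is the K3 surface birational to z² = f(x₁)f(x₂).

**Theorem A.** *The K3 surface X birational to z² = (x₁³ − x₁)(x₂³ − x₂) satisfies weak approximation over k = ℚ(i). More precisely, there is a point b ∈ X(k) whose orbit under Aut_k(X) is dense in ∏_v X(k_v), the product being over all places.*

In particular, Skorobogatov's conjecture holds for X. The Weil restriction of X is a geometrically simply connected fourfold over ℚ with trivial canonical bundle that satisfies weak approximation.

**Theorem B.** *Suppose that E: y² = x(x−1)(x−λ) has complex multiplication by the maximal order of an imaginary quadratic field of odd discriminant. Then Km(E×E) satisfies weak weak approximation over ℚ(λ).*

The transcendental lattice determines the CM field, so Theorem B covers infinitely many geometrically distinct surfaces. Over ℚ we do not obtain weak weak approximation on a K3 surface, but we prove the following.

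**Theorem C.** *Let E/ℚ have all its 2-torsion rational, and let X = Km(E×E). Let 𝒫 be the set of odd primes p of good reduction such that neither E mod p nor its quadratic twist has a subgroup (ℤ/n)², n ≥ 3, of 𝔽_p-points. Then X(ℚ) is dense in ∏_{p∈𝒫∖S} X(ℚ_p) for some finite set S.*

For y² = x³ − x the set 𝒫 contains every p ≡ 3 mod 4, since n must divide both p−1 and p+1.

Finally, we return to the rational elliptic surface E_d: dy² = f(x) of [LS, Thm. 1.2], which has generic rank 0.

**Corollary D.** *Let k and E be as in Theorem A or B, let O = End(E), and let S be the set of omitted places (empty in Theorem A). Let T be a finite set of places outside S. For v ∈ T choose d_v ∈ k_v^×, points P_v, Q_v ∈ E_{d_v}(k_v), and a neighbourhood of (d_v, P_v, Q_v). Then there is a non-thin set of d ∈ k^× for which E_d(k) contains O-independent points P, Q with (d, P, Q) in all these neighbourhoods. These fibres have rank at least 4.*

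### The method

The points of a CM curve over a finite field form a cyclic O-module. Euclid's algorithm therefore moves any pair (P,Q) to a pair (P′,0), and such pairs lie on one rational curve in X. The difficulty is to do this at one place without spoiling the approximation at the others. We keep the other coordinates on the exceptional curve over the origin, which SL₂(O) preserves. To separate the places we use automorphisms of X that do not come from E×E.

Cyclicity of local groups of points is also the basis of [P]. Covering the finite-field points of a Kummer surface by rational curves goes back to Bogomolov and Tschinkel [BT].

## 2. Curves and automorphisms

Let f ∈ k[x] be a monic cubic with three distinct roots in k. Let E be the curve y² = f(x), and X = Km(E×E). Let O ⊂ End_k(E) be ℤ or a maximal imaginary quadratic order. We embed O in k through its action on the tangent space.

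For (P,Q) ∉ E[2]², write [P,Q] for its image in X. For a field K ⊃ k and d ∈ K^×, put

E^d(K) = {(x,y) ∈ E : x ∈ K, y ∈ K√d} ∪ {0}.

This is an O-module. Every K-point of X off the sixteen exceptional curves is [P,Q] with P, Q ∈ E^d(K) for some d.

For ε, η ∈ E[2] we have the following smooth rational curves over k.

- N_{ε,η} is the exceptional curve over (ε,η). Its coordinate t is the slope of the tangent direction.
- R_η is the image of the strict transform of E×{η}. Its coordinate is x = x₁.
- R^ε is the image of the strict transform of {ε}×E. Its coordinate is x₂.

The curve N_{ε,η} meets R_η transversally at t = 0, x = x(ε), and meets R^ε transversally at t = ∞. These 24 curves have no other intersections. Put

**N = N_{0,0}, R = R₀, b = N ∩ R.**

The group GL₂(O) acts on X. An element g maps N_{ε,η} to N_{g(ε,η)} by its usual action on slopes. Elements of SL₂(O) are symplectic, meaning that they preserve the regular 2-form. We write

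u_a(P,Q) = (P, Q + aP).

For a ∈ 2O, the map u_a preserves every N_{ε,η} and acts on it by t ↦ t + a.

Translations by E[2]² also act on X. For ε = (e,0), translation by (ε,0) preserves R and acts on it by

x ↦ e + f′(e)/(x − e).  (1)

We use the following standard facts on K3 surfaces [H, Chs. 2 and 11].

- Birational self-maps are automorphisms.
- A configuration of smooth rational curves over k of Kodaira type I₈ or I₀* is a fibre of a genus one fibration over k.
- Given two sections over k, the fibrewise translation taking one to the other is a symplectic k-automorphism.
- If the two sections meet the same component of an I₈ or I₀* fibre, this translation preserves every component. It acts on the smooth locus through the identity component of the Néron fibre, which is 𝔾_m or 𝔾_a respectively.

**Lemma 2.1.** *Let e, e′, e″ be the roots of f. Put ε = (e,0) and μ = (e″−e)/(e′−e), and let η ∈ E[2] be nonzero. There is a symplectic k-automorphism m_{ε,η} that preserves the following curves and acts on them as shown.*

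| curve | action |
|---|---|
| R | x − e ↦ μ(x − e) |
| R_η | x − e ↦ μ⁻¹(x − e) |
| N and N_{ε,η} | t ↦ μt |
| N_{ε,0} and N_{0,η} | t ↦ μ⁻¹t |

*Proof.* The curves

R, N, R⁰, N_{0,η}, R_η, N_{ε,η}, R^ε, N_{ε,0}

form a cycle of type I₈. (This is one of Oguiso's fibrations [O].) The exceptional curves meeting R at x = e′ and x = e″ are sections. Let m be the translation taking the first to the second.

Then m preserves each component, so it fixes the eight nodes. On R it fixes e and ∞ and sends e′ to e″, which gives the first row. Since m is symplectic, its two eigenvalues at each node are inverse to each other. Going round the cycle, it therefore multiplies each of the successive coordinates

x − e, t, 1/(x₂ − x(η)), 1/t, 1/(x − e), t, x₂ − x(η), 1/t

by μ. ∎

For a finite set T of places and a variety Y, put Y_T = ∏_{v∈T} Y(k_v). Rational points are embedded diagonally, and automorphisms act diagonally. For a subgroup Γ ⊂ Aut_k(X) and a curve or point C, write Γ_C for the stabiliser of C.

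**Lemma 2.2.** *Let T = T′ ⊔ {w}, and let Z be the closure of Γb in X_T. If Γb is dense in X_{T′} and Z ⊃ {b} × X(k_w), then Z = X_T.*

*Proof.* The set Z is closed and Γ-invariant, so it contains the closure of Γb × X(k_w). ∎

We allow T′ = ∅, which starts our inductions. We also use repeatedly that SL₂(O) → SL₂(O/𝔞) is surjective for every nonzero ideal 𝔞.

**Lemma 2.3.** *If P and Q lie in a finite cyclic O-module, then some g ∈ SL₂(O) sends (P,Q) to a pair (P′,0).*

*Proof.* The ring O/𝔞 is a product of local principal ideal rings. In each factor one coordinate divides the other, so elementary operations make the second coordinate zero. Lift the resulting matrix to SL₂(O). ∎

## 3. Proof of Theorem A

In this section k = ℚ(i), O = ℤ[i], f = x³ − x and Γ = Aut_k(X). The element i acts on E by (x,y) ↦ (−x, iy).

### 3.1. Two more automorphisms

**Lemma 3.1.** *For each c ∈ O, some element of Γ_N ∩ Γ_R acts on R by x ↦ x + c. Consequently R(k) ⊂ Γb.*

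*Proof.* Consider the elliptic subgroups

Q = 0, P = 0, Q = P, Q = iP

of E×E. Any two meet transversally, and only at 2-torsion points. So they give four disjoint smooth rational curves C₁ = R, C₂, C₃, C₄ on X, each meeting N once. The divisor Φ = 2N + ΣC_j is a fibre of type I₀*.

The exceptional curves meeting R at x = 0 and x = 1 are sections. Normalise the group 𝔾_a acting on the smooth locus of Φ so that c acts on R by x ↦ x + c. The translation τ between the two sections then acts through 1 ∈ 𝔾_a.

The automorphism ρ(P,Q) = (Q, iP) preserves Φ. It therefore induces an automorphism of the Jacobian fibration, which acts on this 𝔾_a by a scalar κ. If a translation acts through c, its conjugate by ρ is a translation acting through κc. Now ρ² = diag(i,i) acts on R by x ↦ −x, so κ² = −1. Hence ρτρ⁻¹ acts on R by x ↦ x ± i. Both τ and ρτρ⁻¹ preserve N, which proves the first claim.

By (1), Γ_R also induces x ↦ −1/x. Euclid's algorithm in ℤ[i] shows that these maps generate a group acting transitively on ℙ¹(k). ∎

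By weak approximation on ℙ¹, we conclude:

the closure of Γb in X_T contains R_T, for every finite T.  (2)

**Lemma 3.2.** *Put a_j = x_j − 1, r = a₁a₂ and D_j = r + 2 + 3a_j. There is θ ∈ Γ_N such that*

x₂ ∘ θ = (1 − r)(x₂ + 1)/D₂.

*Proof.* Define θ by

a₁′ = −a₁D₂/D₁, a₂′ = −a₂D₁/D₂, z′ = z(1−r)(4−r)/(D₁D₂).

Expanding gives

a₁′a₂′ = r, a_j′ + 1 = (1−r)(a_j+2)/D_j, a_j′ + 2 = (4−r)(a_j+1)/D_j.

Since f(x_j) = a_j(a_j+1)(a_j+2), the equation z² = f(x₁)f(x₂) is preserved. For fixed r we have

a₁′ = −((r+2)a₁ + 3r)/(3a₁ + r + 2),

a Möbius map of determinant −(r−1)(r−4). So θ is birational, and hence an automorphism.

The curve N is the fibre of (x₁,x₂): X → ℙ¹×ℙ¹ over (∞,∞). Along N both a_j have poles and D₁/D₂ = 1, so both a_j′ have poles. Thus θ(N) = N. ∎

### 3.2. Local points

Let w be a finite place. We also write w for its normalised valuation. Let ϖ ∈ O generate its prime ideal, and let M = E^d(k_w).

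By the logarithm, the compact module M has an open submodule isomorphic to O_w. It follows that

M ≅ O_w ⊕ M₁ ⊕ M′,

where M₁ is the finite ϖ-primary torsion and M′ is finite with annihilator prime to ϖ. Both M₁ and M′ are cyclic, because the torsion of E is isomorphic to k/O.

The group SL₂(O) is dense in

G = SL₂(O_w) × SL₂(O/Ann M′),

which acts continuously on M². Thus, for a closed SL₂(O)-invariant set W ⊂ X(k_w), the condition [P,Q] ∈ W is G-invariant.

**Lemma 3.3.** *Let W be such a set, and fix d. If W contains [P,Q] whenever P ∈ M is non-torsion and Q ∈ M₁, then W contains every point [P,Q] with P, Q ∈ M. If w is odd, then M₁ = 0.*

*Proof.* Using G and Lemma 2.3, we can make the O_w-component and the M′-component of Q vanish. So W contains [P,Q] whenever P and Q are not both torsion. Such pairs are dense in M².

Suppose w is odd, of norm q ≥ 5. Then E has good reduction, and the reduction of the endomorphism ϖ is purely inseparable of degree q. Indeed it kills the invariant differential, and for inert w the reduction is supersingular. So E[ϖ] lies in the formal group, and the power series [ϖ](z)/z has constant term ϖ and Weierstrass degree q−1. By Eisenstein's criterion, a nonzero point of E[ϖ] has degree q−1 > 2 over k_w. It cannot lie in M. ∎

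The prime above 2 needs one further computation.

**Lemma 3.4.** *Let ϖ = 1+i.*

*(a) If d is a nonsquare in k_w, then M₁ = E[2]. If d is a square, then M₁ = E[ϖ³]. The points of E[ϖ³] ∖ E[2] are those with x = ±i.*

*(b) For every non-torsion P ∈ E(k_w) there is A ∈ E[ϖ³] with w(x(P+A)) ≤ −2.*

*Proof.* (a) We have M₁ = E[ϖⁿ] for some n ≥ 2. The points of E[ϖ³] ∖ E[2] are the halves of (0,0). They have x = ±i, and f(±i) = (1∓i)². The other points of order 4 have x = ±1 ± √2, and √2 ∉ ℚ₂(i).

(b) Put x = x(P), and suppose first that w(x) ≠ 0. Then w(f(x)) is w(x) or 3w(x), so w(x) is even. Adding (0,0) replaces x by −1/x, and the claim follows.

Now suppose x is a unit. It suffices to find a translate of P whose x-coordinate is not a unit. We have w(x−ζ) ≥ 3 for some ζ ∈ {±1, ±i}. Take A with x(A) = ζ.

If ζ = ±1, then x(P+A) = ζ + 2/(x−ζ) has negative valuation. If ζ = ±i, the addition formula gives

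x(P+A) + x(P−A) = 2ζ(x+ζ)²/(x−ζ)².

Since w(x+ζ) = 2, the right side has valuation 6 − 2w(x−ζ) ≤ 0. The residue field is 𝔽₂, so a sum of two units has positive valuation. Hence one of x(P±A) is not a unit. ∎

### 3.3. Adding a finite place

**Proposition 3.5.** *Let T′ be a finite set of odd finite places, and let w ∉ T′ be any finite place. The closure Z of Γb in X_{T′} × X(k_w) contains N_{T′} × X(k_w).*

*Proof.* Put

W = {ξ ∈ X(k_w) : N_{T′} × {ξ} ⊂ Z}.

This set is closed and Γ_N-invariant. In particular it is invariant under GL₂(O), under θ, and under every m_{ε,η}. We must show that W = X(k_w).

**Step 1: R(k_w) ⊂ W.** Fix y ∈ N_{T′}. The group SL₂(O_v) acts transitively on N(k_v), and the places of T′ do not divide 2ϖ. So there are g_n ∈ SL₂(O) with

g_n ≡ 1 mod 2ϖⁿ, g_n b → y in N_{T′}.

Suppose that ξ ∈ R(k_w) satisfies g_nξ → ξ. By (2) we have (b,ξ) ∈ Z, and so (y,ξ) = lim g_n(b,ξ) ∈ Z. This applies to two kinds of points.

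- The points x = 0 and x = ∞ of R. Each lies on an exceptional curve preserved by g_n, and g_n acts there by Möbius maps tending w-adically to the identity.
- The points [P,0] with w(x(P)) < 0. Here P lies in the formal group of the equation y² = x³ − x over an extension of degree at most 2. Each a ∈ O acts on that group by a series az + ⋯ with integral coefficients. Hence (g_n − 1)(P,0) → 0.

Since y was arbitrary, these points lie in W. By Lemma 3.1 the points x ∈ O lie in W, and by closedness so do all points x ∈ O_w. This proves Step 1.

If w is odd, Lemma 3.3 now shows that W contains every point off the exceptional curves, so W = X(k_w). From now on ϖ = 1+i.

**Step 2: N_{ε,η}(k_w) ⊂ W for ε = (1,0) and every η.** By Step 1, W contains the point t = 0 of N_{ε,0}. On this curve the u_a with a ∈ 2O act by t ↦ t + a. Lemma 2.1 with (e,e′,e″) = (1,0,−1) has μ = 2, and so supplies t ↦ t/2. Since O[1/2] is dense in k_w, we get N_{ε,0}(k_w) ⊂ W. Finally E[2] = Oε, so suitable maps u_a carry N_{ε,0} to each N_{ε,η}.

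**Step 3: R_η(k_w) ⊂ W for η ≠ 0.** Let Y ⊂ k_w be the set of finite x-coordinates of points of W ∩ R_η(k_w). It is closed, and it contains 1 by Step 2.

Apply Lemma 2.1 to the orderings (1,0,−1) and (−1,0,1). It shows that Y is invariant under the group generated by x ↦ 2x − 1 and x ↦ 2x + 1. This group contains x ↦ x + 1 and x ↦ 2x. Therefore

Y ⊃ ℚ₂, Y + ℚ₂ = Y, 2Y = Y.

Choose a non-torsion point P with x(P) ∈ ℚ₂. It lies in M = E^d(k_w) for d = f(x(P)). For u ∈ 1 + 2O_w, the element (diag(u,u⁻¹), 1) of G sends (P,η) to a pair (P_u,η), and the points P_u fill a neighbourhood of P in M. Since x is a local homeomorphism at P, the set Y contains a neighbourhood of x(P). It therefore contains a neighbourhood of 0, and so Y = k_w.

**Step 4: the remaining points.** By Steps 1 and 3 and Lemmas 3.3 and 3.4(a), W contains every [P,Q] belonging to a nonsquare d. For square d, it remains to treat the case where P ∈ E(k_w) is non-torsion and x(Q) = ±i.

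Applying diag(1,i) if necessary, assume x(Q) = i. The point Q generates E[ϖ³]. By Lemma 3.4(b), after applying a map (P,Q) ↦ (P + aQ, Q) we may assume w(x(P)) ≤ −2.

In the notation of Lemma 3.2 we now have w(a₂) = w(i−1) = 1 and w(r) ≤ −1. Hence w(1−r) = w(r) = w(D₂). So the coordinate

x₂′ = (1−r)(1+i)/D₂

of θ[P,Q] has valuation 1, and so does f(x₂′). Thus θ[P,Q] lies off the exceptional curves and belongs to a nonsquare d. It is therefore in W. Since θ ∈ Γ_N, the point [P,Q] is in W too. ∎

### 3.4. End of the proof

Let T′ be any finite set of finite places. Add its places one at a time, with the place above 2 last if it occurs. By Proposition 3.5 and Lemma 2.2, Γb is dense in X_{T′}.

It remains to add the complex place. Let Z be the closure of Γb in X_{T′} × X(ℂ). Take a prime ℓ ≡ 3 mod 4 lying under no place of T′, and a nonzero P ∈ E[ℓ]. By (2), (b,[P,0]) ∈ Z.

Every g ∈ SL₂(O/ℓ) has a sequence of lifts to SL₂(O) tending to 1 at the places of T′. Hence (b, g[P,0]) ∈ Z. As O/ℓ is a field, g(P,0) runs through all nonzero points of E[ℓ]². The union of these sets over all such ℓ is dense in (E×E)(ℂ). So Z ⊃ {b} × X(ℂ), and Lemma 2.2 completes the proof of Theorem A. ∎

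## 4. Proofs of Theorems B and C

Now let f = x(x−1)(x−λ) and k = ℚ(λ), and let F be the fraction field of O. Let Γ be the group generated by SL₂(O), the translations by E[2]², and the m_{ε,η}. It is finitely generated. In this section O_w is the valuation ring of k_w and 𝔽_w is its residue field.

Call an odd place w of good reduction *admissible* if the following holds. For any two 𝔽_w-points P, Q on the reduction of E, or on its quadratic twist, some g ∈ SL₂(O) sends (P,Q) to a pair (P′,Q′) with 2Q′ = 0.

**Theorem 4.1.** *Suppose that λ and λ⁻¹ are not conjugate over F. There is a finite set S of places such that Γb is dense in X_T for every finite set T of admissible places outside S.*

Put ε₀ = (0,0) ∈ E[2], N′ = N_{ε₀,0} and b′ = R ∩ N′.

### 4.1. Groups acting on the rational curves

**Lemma 4.2.** *There is a nonzero ideal 𝔠 ⊂ O_k such that the following hold for all c ∈ 𝔠.*

*(a) For each η, some element of Γ_N preserves R_η and acts on it by x ↦ x + c.*

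*(b) For each (ε,η), some element of Γ_N preserves N_{ε,η} and acts on it by t ↦ t + c.*

*(c) Some symplectic element of Γ fixes N pointwise and acts on N′ by t ↦ t + c. The same holds with N and N′ exchanged.*

*Proof.* Each multiplier μ in Lemma 2.1 generates k over ℚ. So a nonzero subgroup of k that is stable under multiplication by μ, or by μ⁻¹, contains a nonzero ideal of O_k. In each of the finitely many cases we exhibit such a subgroup of translations.

(a) Lemma 2.1 gives two elements of Γ_N acting on R_η as nontrivial homotheties with different centres. Their commutator is a nontrivial translation. Conjugating by one of them multiplies translations by μ^{±1}.

(b) Conjugate u₂ by the powers of an automorphism from Lemma 2.1 that preserves N_{ε,η}.

(c) Let m = m_{ε₀,ε₀} with (e,e′,e″) = (0,1,λ). It acts on N by t ↦ λt and on N′ by t ↦ λ⁻¹t. For a polynomial h with coefficients a_j ∈ 2O, put

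u_h = ∏_j m^j u_{a_j} m^{−j}.

This element is symplectic. It acts on N by t ↦ t + h(λ), and on N′ by t ↦ t + h(λ⁻¹). By hypothesis there is an h with h(λ) = 0 ≠ h(λ⁻¹). Its multiples by integer polynomials give the required subgroup. The other assertion is symmetric. ∎

Choose a finite set S containing the archimedean places, the places dividing 2𝔠, and the places where λ or 1−λ is not a unit. The Kummer construction gives a smooth projective model 𝒳 of X over O_{k,S}. Enlarge S so that the action of Γ extends to 𝒳.

For w ∉ S, the *residue discs* are the fibres of the reduction map X(k_w) → 𝒳(𝔽_w). The group Γ permutes them. Write D(ξ) for the disc containing, or lying over, a point ξ.

**Lemma 4.3.** *Let T be finite and disjoint from S. Each of the following actions has all its orbits dense:*

1. *Γ_R acting on R_T;*
2. *Γ_N ∩ Γ_{N_{ε,η}} acting on (N_{ε,η})_T;*
3. *the subgroup of Γ_N fixing N′ pointwise, acting on N_T.*

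*Proof.* By Lemma 4.2, each group induces all translations by 𝔠. In case 1 it also induces their conjugates by x ↦ λ/x, by (1). In cases 2 and 3 it induces their conjugates by t ↦ t/(1+2t). This is because (P,Q) ↦ (P+2Q,Q) preserves every exceptional curve, and so normalises the group.

The ideal 𝔠 is dense in ∏_{v∈T} O_v. So the closure of the group in ∏_{v∈T} PGL₂(k_v) contains, in each factor separately, the integral unipotent groups fixing ∞ and fixing a second point, namely 0 or 1/2. These generate the image of SL₂(O_v), which is transitive on ℙ¹(k_v). ∎

### 4.2. Filling one residue disc

**Lemma 4.4.** *For all but finitely many w, the closure of Γ_b·R(k_w) contains D(b′).*

*Proof.* Choose local parameters z₁ and z₂ on E, at ε₀ and 0 respectively, that change sign under −1. Scale them so that t = z₂/z₁ restricts to the slope on N′, and put s = z₁². Then s and t are étale coordinates on X along the affine line L = N′ ∖ {t = ∞}. Near b′ we have N′ = {s = 0} and R = {t = 0}.

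Let c run through a ℤ-basis of 𝔠. For each c take a symplectic u ∈ Γ fixing N pointwise and translating N′ by c. In particular u ∈ Γ_b. On the first-order neighbourhood Spec k[s,t]/(s²) of L we have

u^*s = βs, u^*t = t + c + s·q(t),

with β ∈ k[t]^× = k^× and q ∈ k[t]. Along L the regular 2-form is a constant multiple of ds∧dt, so β = 1.

Let p be the residue characteristic of w. After excluding finitely many w, we may assume that:

- these coordinates and identities extend over O_w;
- w is unramified over p, and the elements c generate O_w as a ℤ_p-module;
- p > deg q + 1 for each of the polynomials q.

Put g = u^p. Modulo s² we have g^*s = s and

g^*t = t + pc + s Σ_{j=0}^{p−1} q(t + jc).

The sum is divisible by p, because Σ_j jⁿ ≡ 0 mod p for 0 ≤ n ≤ p−2.

Identify D(b′) with O_w² by the coordinates ξ = (s/p, t/p). Then g preserves this disc and has the form

g(ξ) = ξ + (0,c) + pφ(ξ).

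Here φ is a pair of convergent power series over O_w, and φ mod p depends only on the first coordinate. In particular g is an isometry, and φ∘g ≡ φ mod p.

We claim that, as power series,

g^{pⁿ}(ξ) ≡ ξ + pⁿ(0,c) mod p^{n+1} for all n ≥ 0.  (3)

Suppose that h = g^{pⁿ} has the form ξ + pⁿ(0,c) + p^{n+1}ψ(ξ). Then ψ∘h ≡ ψ mod p. For n = 0 this was just shown, and for n ≥ 1 it holds because h is the identity mod p. Iterating p times gives h^p(ξ) ≡ ξ + p^{n+1}(0,c) mod p^{n+2}, which proves (3).

Now let ξ ∈ D(b′). The elements c span 𝔽_w over 𝔽_p. Using (3) to correct one p-adic digit at a time, we find elements γ_n of the group generated by the maps g such that the second coordinate of γ_nξ is divisible by pⁿ. Thus γ_nξ is congruent mod pⁿ to a point ξ_n of R(k_w) ∩ D(b′). Since γ_n is an isometry, γ_n⁻¹ξ_n → ξ. ∎

Add the places excluded by Lemma 4.4 to S.

### 4.3. Proof of Theorem 4.1

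Write T = T′ ⊔ {w}, and let Z be the closure of Γb in X_T. By Lemma 2.2 and induction, it suffices to show that

W = {ξ ∈ 𝒳(𝔽_w) : N_{T′} × D(ξ) ⊂ Z}

is all of 𝒳(𝔽_w). The set W is Γ_N-invariant.

**Two discs.** By Lemma 4.3(1), Z contains R_T, and hence {b} × R(k_w). Lemma 4.4 then gives Z ⊃ {b} × D(b′).

By Lemma 4.3(1) again, there are δ_n ∈ Γ_R with δ_n b → b at T′ and δ_n b′ ∈ D(b) at w. Each δ_n maps D(b′) onto D(b). Passing to the limit gives Z ⊃ {b} × D(b).

Let y ∈ N_{T′}. By Lemma 4.3(3), there are γ_n ∈ Γ fixing b′, with γ_n b → y at T′ and γ_n b ∈ D(b) at w. They preserve both D(b) and D(b′). Passing to the limit, we see that the reductions of b and b′ lie in W.

**The rational curves.** Lemma 4.2(a) now gives R(𝔽_w) ⊂ W. By Lemma 4.3(2), W contains N_{ε,η}(𝔽_w) as soon as it contains one point of it. So W contains the 𝔽_w-points of each N_{η,0}. Applying SL₂(O), it contains those of N_{0,η} and N_{η,η}.

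For η ≠ 0, the curve R_η meets N_{0,η} at x = ∞ and meets N_{η,η} at a finite point. Lemma 4.2(a) therefore gives R_η(𝔽_w) ⊂ W. Every exceptional curve meets some R_η, so W contains the 𝔽_w-points of all sixteen.

**The remaining points.** Any other point of 𝒳(𝔽_w) is [P,Q], where P and Q are 𝔽_w-points of the reduction of E or of its twist. Since w is admissible, SL₂(O) moves this point onto some R_η. Hence it lies in W. ∎

### 4.4. Proof of Theorem B

Let O be the maximal order of the CM field F, with odd discriminant Δ. Then E[2] ≅ O/2O, and (O/2O)^× has order 1 or 3. We check the three conditions needed for Theorem 4.1.

*We have F ⊂ k, so that O ⊂ End_k(E).* Otherwise some σ ∈ Gal(k̄/k) satisfies σ(aP) = ā·σ(P) for all a ∈ O. As σ fixes E[2] pointwise, a ≡ ā mod 2O for all a ∈ O. This fails for a = (1+√Δ)/2.

*The numbers λ and λ⁻¹ are not conjugate over F.* Suppose that σ fixes F and σλ = λ⁻¹. Compose σ: E(k̄) → E^σ(k̄) with the isomorphism E^σ → E given by (x,y) ↦ (λx, λ^{3/2}y). The composite is O-linear. It fixes (0,0) and exchanges (1,0) with (λ,0). This gives an element of order 2 in (O/2O)^×, a contradiction.

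*Every odd place of good reduction is admissible.* Let p be the residue characteristic, and take a finite O-submodule of the reduced curve. Its prime-to-p part embeds in some E[n] ≅ O/nO, so it is a cyclic O-module. Its p-part is a cyclic group. Hence the submodule is cyclic, and Lemma 2.3 applies.

Theorem B now follows from Theorem 4.1. ∎

### 4.5. Proof of Theorem C

Quadratic twisting does not change X, and it changes 𝒫 by only finitely many primes. So we may assume f = x(x−1)(x−λ) with λ ∈ ℚ. After reordering the roots, we may also assume λ ≠ −1. Take O = ℤ. Then λ ≠ λ⁻¹, so Theorem 4.1 applies.

Let p ∈ 𝒫, and let P and Q be 𝔽_p-points of the reduction or of its twist. Then ⟨P,Q⟩ ≅ ℤ/n × ℤ/nn′ with n ≤ 2. By the Smith normal form, some g ∈ SL₂(ℤ) sends (P,Q) to a pair whose second coordinate is killed by n. So p is admissible. ∎

## 5. Proof of Corollary D

Let V be the smooth threefold of triples (d,P,Q) with d ≠ 0 and P, Q ∈ E_d. The functions (x₁, x₂, z = dy₁y₂) and y₁ make V birational to X × 𝔸¹. Approximation at a given finite set of places is a birational invariant of smooth varieties. So V(k) is dense in V_{T₁} for every finite T₁ disjoint from S.

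Let Θ ⊂ k^× be thin. By [Se, Thm. 3.5.3], there are a finite set T₀ of places disjoint from S ∪ T and a nonempty open subset of ∏_{v∈T₀} k_v^× that misses Θ. We require d to lie in this open set.

By Northcott's theorem, only finitely many torsion points of E have x-coordinate in k. So there is a prime 𝔩 of O such that no E_d(k) has nonzero 𝔩-torsion. Choose two finite places w₁, w₂ outside S ∪ T ∪ T₀ that are prime to the norm of 𝔩 and split completely in k(E[𝔩]). Then there are points

G_j ∈ E(k_{w_j}) ∖ 𝔩E(k_{w_j}), j = 1, 2.

We require (d,P,Q) to be close to (1,G₁,0) at w₁ and close to (1,0,G₂) at w₂.

Some point of V(k) satisfies these conditions together with the prescribed ones at T. For this point d ∉ Θ. The subgroups 𝔩E(k_{w_j}) are open, so the conditions at w₁ and w₂ make P and Q linearly independent in E_d(k)/𝔩E_d(k). The localisation of E_d(k) at 𝔩 is free, so P and Q are O-independent.

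Thus the set of suitable d is contained in no thin set. ∎
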